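\documentclass[10pt,twocolumn,prl]{revtex4}
\usepackage{amssymb}
\usepackage{amsmath}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\bg}{\boldsymbol{\gamma}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\be}{\mathbf{e}}
\begin{document}
\title{Entanglement Hidden from All Sequences of Local Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Local quantum theories obey stronger inequalities than general local theories,
so an entangled state may look local in a Bell test. It has remained open
whether this difference survives when each particle is measured repeatedly, with
a free choice of measurement at every step. We show that it does. An explicit
local and causal model reproduces all sequences of generalized measurements on
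the two-qubit Werner state up to visibility $\sqrt{5/27}\approx0.430$. It also
covers a neighborhood of every full-rank separable two-qubit state, and states
that violate the quantum locality inequality of Chen, Yu and Zhang. In higher
dimensions such violations are unbounded. Finally, when one side is described
quantum mechanically, sequences of three measurements push the Werner threshold
strictly below its single-measurement value $1/2$.
\end{abstract}
\maketitle

Bell's theorem \cite{Bell} shows that some predictions of quantum mechanics (QM)
cannot be explained by common causes acting locally. Every entangled pure state
leads to such predictions \cite{Gisin}. Werner \cite{Werner}, however, found
entangled mixed states with a local model for all projective measurements.
Popescu \cite{Popescu} then noticed that such a model may fail once each
particle is measured twice, because the first outcome must not depend on the
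second setting. Is entanglement then the same thing as nonlocality, provided the
observers may measure their particles as often and as gently as they like?

Chen, Yu and Zhang \cite{CYZ} argued that two notions of locality must be kept
apart. For two orthogonal spin settings per site they combined the correlation
functions into
$X=E(\mathbf{a},\mathbf{b}_{\perp})+E(\mathbf{a}_{\perp},\mathbf{b})$ and
$Y=E(\mathbf{a},\mathbf{b})-E(\mathbf{a}_{\perp},\mathbf{b}_{\perp})$.
Any local theory (LT), and in particular any local realistic theory (LRT), obeys
$|X\pm Y|\leq2$. A local quantum theory (LQT) obeys the stronger ``quantum
locality inequality''
\begin{equation}
X^{2}+Y^{2}\leq1 \label{qli}
\end{equation}
(see also Ref.~\cite{Uffink}). This gives the last step, LT/LRT$\,\supset\,$LQT,
of their hierarchy of theories. Their example is the Werner state
\begin{equation}
\rho_{W}(x)=x|\psi^{-}\rangle\langle\psi^{-}|+(1-x)I/4,
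\end{equation}
where $|\psi^{-}\rangle$ is the singlet. It is entangled for $x>1/3$, violates
(\ref{qli}) for $x>1/2$, and violates $|X\pm Y|\leq2$ only for $x>1/\sqrt{2}$.
This comparison involves just four correlation functions. A richer experiment on
the same state might still exclude every local theory.

Later work has treated larger classes of experiments. For one generalized
measurement per site, $\rho_{W}$ was shown to be local for $x\leq5/12$
\cite{Barrett} and then for $x\leq1/2$ \cite{half}. The latter value is optimal
if Bob's probabilities are quantum \cite{WJD}. Without that requirement, the
exact threshold was very recently found to be $1/K_{G}(3)\approx0.692$, with
$K_{G}(3)$ a Grothendieck constant \cite{exact}. For a fixed filter followed by
one measurement, Hirsch \textit{et al.} \cite{Hirsch} proved locality up to
$x\approx0.36$, and this has just been extended to $x\leq1/2$ \cite{filters}.
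These results provide a separate model for each filter. They do not describe
experiments with a choice of setting at every step \cite{Teufel,Zukowski,Gallego}.

For such experiments, Teufel \textit{et al.} \cite{Teufel} gave a model
restricted to ideal projective measurements on qubits, where the first
nontrivial measurement already destroys the entanglement. They conjectured that
in local dimension $d>2$ no entangled state has a local causal model. Hirsch
\textit{et al.} \cite{Hirsch} asked whether their states have a model for
arbitrary sequences on both sides. To our knowledge, no such model has been
given for any entangled state.

In this Letter we construct one. It shows that the inclusion
LT/LRT$\,\supset\,$LQT stays strict when \textit{all sequences of local
measurements} on a pair are admitted, and that this is so even for some states
violating (\ref{qli}). It answers the question of Ref.~\cite{Hirsch} and
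disproves the conjecture of Ref.~\cite{Teufel}. We also show that no model with
quantum probabilities on Bob's side can reach $x=1/2$, so the optimal models of
Ref.~\cite{half} do not extend to sequences.

In each run Alice and Bob share one pair in a state $\rho$, and each performs a
finite sequence of measurements. A measurement is any quantum instrument with
finitely many outcomes. It may be weak, may use ancillas and quantum memory, and
may be chosen in view of earlier outcomes. A \textit{history} $h$ lists Alice's
instruments and outcomes so far. We write $ha$ for $h$ continued by one more
instrument (left implicit) with outcome $a$. QM assigns to $h$ a positive
operator $A_{h}$ on her original particle, with
\begin{equation}
A_{\emptyset}=I,\qquad\sum_{a}A_{ha}=A_{h} \label{tree}
\end{equation}
for every instrument. Bob's histories $k$ have operators $B_{k}$ with the same
properties, and QM predicts
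\begin{equation}
P(h,k)=\Tr[\rho\,A_{h}\otimes B_{k}]. \label{qm}
\end{equation}

A local theory explains these probabilities by a common cause $\mu$ whose
distribution is independent of all settings,
\begin{equation}
P(h,k)=\int P(d\mu)\,P_{A}(h|\mu)\,P_{B}(k|\mu). \label{loc}
\end{equation}
No outcome may depend on a later setting, so
\begin{equation}
P_{A}(\emptyset|\mu)=1,\qquad\sum_{a}P_{A}(ha|\mu)=P_{A}(h|\mu) \label{causal}
\end{equation}
for every instrument, and likewise for Bob \cite{Teufel,Zukowski,Gallego}. We
call $\rho$ \textit{sequentially local} if a single such model reproduces
(\ref{qm}) for all histories. Realism adds no restriction, since the random
numbers used at each step can be included in $\mu$ \cite{Teufel}. If
$P_{B}(k|\mu)=\Tr[\rho_{\mu}B_{k}]$ for some states $\rho_{\mu}$, we speak of a
sequential local hidden state (LHS) model, following Ref.~\cite{WJD}. If both
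responses are quantum we have an LQT, and $\rho$ is separable.

Two known properties of these models will be used. First, they can be mixed.
Second, they survive local filtering \cite{Teufel,Zukowski}. Indeed, after first
steps $h_{0}$ and $k_{0}$, one reweights $P(d\mu)$ by
$P_{A}(h_{0}|\mu)P_{B}(k_{0}|\mu)$ and conditions each response on its own first
step. Both operations preserve the LHS form.

We now state the central result. Let $\gamma_{1},\ldots,\gamma_{D}$ ($D\geq2$)
be mutually anticommuting observables on $\mathbb{C}^{d}$ with
$\gamma_{i}^{2}=I$, and let $\gamma_{1}^{\prime},\ldots,\gamma_{D}^{\prime}$ be
another such family. For qubits these are spin components along orthogonal
directions. Put
\begin{equation}
R_{D}=\frac{1}{d^{2}}\Big(I+x_{D}\sum_{i=1}^{D}\gamma_{i}\otimes
\gamma_{i}^{\prime}\Big),\quad x_{D}=\frac{1}{D}\sqrt{\frac{D+2}{3}}. \label{RD}
\end{equation}
\textit{The numbers $\Tr[R_{D}A_{h}\otimes B_{k}]$ are reproduced, for all
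histories, by a sequential LHS model.} The operator $R_{D}$ need not be
positive. Physical states will be obtained from it by mixing.

For the proof we first translate Alice's histories into geometry. Define
\begin{equation}
p_{h}=\Tr A_{h}/d,\qquad\br_{h}=\Tr[A_{h}\bg]/\Tr A_{h},
\end{equation}
discarding histories with $p_{h}=0$, which never occur. Since
$(\bw\cdot\bg)^{2}=I$ for every unit vector $\bw$, we have $|\br_{h}|\leq1$. For
one further measurement write $\br=\br_{h}$, $\br_{a}=\br_{ha}$,
$q_{a}=p_{ha}/p_{h}$ and $\bv_{a}=\br_{a}-\br$. Equation (\ref{tree}) gives
\begin{equation}
\sum_{a}q_{a}=1,\qquad\sum_{a}q_{a}\bv_{a}=0. \label{mart}
\end{equation}
Thus $\br_{h}$ performs an unbiased walk in the unit ball, starting at the
origin.

As in Werner's model, the common cause is a uniformly random unit vector
$\bl\in\mathbb{R}^{D}$. Bob answers as QM prescribes for the state
$(I+\bl\cdot\bg^{\prime})/d$. Since
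\[
\Tr[R_{D}A_{h}\otimes B_{k}]
=p_{h}\Tr\big[B_{k}(I+x_{D}\br_{h}\cdot\bg^{\prime})/d\big],
\]
it suffices to give Alice a step-by-step rule for which
\begin{equation}
P(h)=p_{h},\qquad\langle\bl\rangle_{h}=x_{D}\br_{h}. \label{goal}
\end{equation}
Here $\langle\bl\rangle_{h}$ is the mean of $\bl$ conditioned on $h$.

Her rule uses a \textit{label} $(\bn,\kappa)$, made of a unit vector
$\bn\in\mathbb{R}^{D}$ and a number $\kappa\in[0,1]$. Let $d\bn$ be the uniform
probability measure on the sphere. Let $\omega$ be the distribution under which
$\kappa=1$ with probability $1/D$, and $\kappa$ is otherwise uniform on $[0,1]$.
Its second moment is
\begin{equation}
M=\int\kappa^{2}\,\omega(d\kappa)=\frac{D+2}{3D}.
\end{equation}
We need the following fact. \textit{For every unit vector $\bv$ there is a joint
distribution $Q_{\bv}$ of $(\bn,\kappa,\bl)$ under which the label has
distribution $D(\bn\cdot\bv)^{2}d\bn\,\omega(d\kappa)$, the mean of $\bl$ given
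the label is $\kappa\bn$, and $\bl$ by itself is uniform on the sphere.}

To see this, draw the label as stated and write
$\bn=t\bv+\sqrt{1-t^{2}}\,\be$. The unit vector $\be\perp\bv$ is uniformly
distributed and independent of $(t,\kappa)$. Set
\begin{equation}
\bl=\kappa t\,\bv\pm\sqrt{1-\kappa^{2}t^{2}}\;\be,
\end{equation}
choosing the signs with probabilities $(1\pm\beta)/2$, where
$\beta=\kappa\sqrt{1-t^{2}}/\sqrt{1-\kappa^{2}t^{2}}\leq1$. The conditional mean
of $\bl$ is then $\kappa\bn$. The direction $\pm\be$ is uniform and independent
of $s=\kappa t$, so it remains to find the distribution of $s$. One coordinate
of a uniform unit vector has density $g(t)\propto(1-t^{2})^{(D-3)/2}$, and our
$t$ has density $Dt^{2}g(t)$. Hence $s$ has density
\begin{align}
&s^{2}g(s)+(D-1)\int_{|s|}^{1}t\,g(t)\,dt\nonumber\\
&\qquad=s^{2}g(s)+(1-s^{2})g(s)=g(s),
\end{align}
and $\bl$ is uniform. The step of multiplying a square-biased variable by a
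uniform one is the zero-bias transformation of probability theory \cite{zero}.

Now set $c=1/\sqrt{DM}$ and associate with each label the function
\begin{equation}
L(\br)=(c\kappa+\bn\cdot\br)^{2}.
\end{equation}
Expanding the squares and using (\ref{mart}) gives
\begin{align}
1-|\br|^{2}&=\sum_{a}q_{a}(1-|\br_{a}|^{2})+\sum_{a}q_{a}|\bv_{a}|^{2},
\label{loss}\\
\sum_{a}q_{a}L(\br_{a})&=L(\br)+\sum_{a}q_{a}(\bn\cdot\bv_{a})^{2}.
\label{gain}
\end{align}
On average, then, a measurement lowers $1-|\br|^{2}$ and raises $L$. The model
uses the first change to pay for the second.

At any time Alice is either \textit{blank} or holds a label, which she then
keeps for the rest of the run. Before the first measurement she tosses a fair
coin. On heads she is blank. On tails she draws $\kappa$ from
$\kappa^{2}\omega(d\kappa)/M$ and sets $\bn=\pm\bl$ with probabilities
$(1\pm\kappa)/2$. She treats each measurement as follows.

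(i) If she is blank, she picks one term on the right of (\ref{loss}) with
probability proportional to its value. If the term is $q_{a}(1-|\br_{a}|^{2})$,
she announces $a$ and stays blank. If it is $q_{a}|\bv_{a}|^{2}$, she draws a
label from $Q_{\bv_{a}/|\bv_{a}|}$ conditioned on her $\bl$, and goes on to (ii).

(ii) If she holds a label, old or new, she announces a freshly drawn outcome
$a$, with probability
\begin{equation}
\frac{q_{a}L(\br_{a})}{\sum_{a^{\prime}}q_{a^{\prime}}L(\br_{a^{\prime}})}.
\label{rule}
\end{equation}
If all the weights in (i) or (ii) vanish she answers arbitrarily. The formulas
below show that this has probability zero. The procedure refers neither to Bob
nor to later settings, so (\ref{loc}) and (\ref{causal}) hold by construction.

We claim that for every history
\begin{align}
P(h,\text{blank})&=\tfrac{1}{2}\,p_{h}(1-|\br_{h}|^{2}),\label{inv1}\\
P(h,d\bn,d\kappa)&=\tfrac{D}{2}\,p_{h}L(\br_{h})\,d\bn\,\omega(d\kappa).
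\label{inv2}
\end{align}
We also claim that $\bl$ is uniform given the event in (\ref{inv1}), and has
mean $\kappa\bn$ given the event in (\ref{inv2}). For $h=\emptyset$ these claims
follow from the initial step, because $Dc^{2}=1/M$.

Suppose they hold for $h$. The choice of a term in (i) does not depend on $\bl$,
so $\bl$ is still uniform after that choice. Terms of the first kind give
probability $\frac{1}{2}p_{h}q_{a}(1-|\br_{a}|^{2})$, which is (\ref{inv1}) for
$ha$. A term of the second kind occurs with probability
$\frac{1}{2}p_{h}q_{a}|\bv_{a}|^{2}$, and then $(\bn,\kappa,\bl)$ has exactly
the distribution $Q_{\bv_{a}/|\bv_{a}|}$. The new labels therefore carry the
weight
\[
\tfrac{D}{2}\,p_{h}\sum_{a}q_{a}(\bn\cdot\bv_{a})^{2}\,d\bn\,\omega(d\kappa),
\]
and for them too the mean of $\bl$ is $\kappa\bn$. By (\ref{gain}), old and new
labels together enter step (ii) with weight
$\frac{D}{2}p_{h}\sum_{a}q_{a}L(\br_{a})\,d\bn\,\omega(d\kappa)$. Multiplying by
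(\ref{rule}) gives (\ref{inv2}) for $ha$. Given the label, (\ref{rule}) does not
depend on $\bl$, so the conditional mean is unchanged. This completes the
induction.

Finally we integrate over labels, using $\int n_{i}n_{j}\,d\bn=\delta_{ij}/D$
and the vanishing of odd moments:
\begin{align}
\frac{P(h)}{p_{h}}&=\frac{1-|\br_{h}|^{2}}{2}
+\frac{Dc^{2}M+|\br_{h}|^{2}}{2}=1,\nonumber\\
\langle\bl\rangle_{h}&=\frac{D}{2}\int L(\br_{h})\,\kappa\bn\,d\bn\,
\omega(d\kappa)=cM\,\br_{h}.
\end{align}
Since $cM=\sqrt{M/D}=x_{D}$, this is (\ref{goal}), and the proof is complete.
The visibility does not decrease with the length of the sequence.

We turn to the consequences for two qubits, where $x_{2}=1/\sqrt{3}$ and
$x_{3}=\sqrt{5/27}$. Taking $\gamma_{i}=\sigma_{i}$ and
$\gamma_{i}^{\prime}=-\sigma_{i}$ gives $R_{3}=\rho_{W}(x_{3})$. After mixing
with white noise, we find that \textit{the Werner state is entangled and
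sequentially local for}
\begin{equation}
1/3<x\leq\sqrt{5/27}\approx0.430. \label{werner}
\end{equation}
This range contains all the entangled states of Ref.~\cite{Hirsch}. Embedding
each qubit in $\mathbb{C}^{d}$ is a local operation, and a little white noise
then makes the state full rank while keeping it entangled. The conjecture of
Ref.~\cite{Teufel} therefore fails for every $d>2$, even for full-rank states.

More generally, consider a state
$\rho_{T}=\frac{1}{4}(I+\sum_{i}T_{i}\,\sigma_{i}\otimes\sigma_{i})$, with the
axes numbered so that the $t_{i}=|T_{i}|$ satisfy $t_{1}\geq t_{2}\geq t_{3}$.
It is separable iff $t_{1}+t_{2}+t_{3}\leq1$ \cite{Horodecki}. Every full-rank
two-qubit state is obtained from such a normal form by invertible local filters
\cite{normal}. \textit{The state $\rho_{T}$, and every state obtained from it by
local filters, has a sequential LHS model if}
\begin{equation}
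(t_{1}-t_{2})+\sqrt{3}\,(t_{2}-t_{3})+\sqrt{27/5}\;t_{3}\leq1. \label{crit}
\end{equation}
To prove this, take $\gamma_{i}=\sigma_{i}$ and
$\gamma_{i}^{\prime}=\pm\sigma_{i}$ with the sign of $T_{i}$, and let
$R_{1}=\frac{1}{4}(I+\gamma_{1}\otimes\gamma_{1}^{\prime})$, which is separable.
Then $\rho_{T}$ is the mixture of $R_{1}$, $R_{2}$ and $R_{3}$ whose weights are
the three terms of (\ref{crit}), with the remaining weight on $I/4$.

The left side of (\ref{crit}) is at most $t_{1}+0.74\,t_{2}+0.60\,t_{3}$. For a
full-rank separable state it is strictly below $1$. If $t_{2}>0$ this follows
from separability, and if $t_{2}=0$ it follows because full rank requires
$t_{1}<1$. Moreover, the $t_{i}$ depend continuously on a full-rank state,
because $(1,t_{1}^{2},t_{2}^{2},t_{3}^{2})$ is proportional to the spectrum of
$C\eta C^{T}\eta$ \cite{normal}. Here
$C_{ij}=\Tr[\rho\,\sigma_{i}\otimes\sigma_{j}]$ for $i,j=0,\ldots,3$, with
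$\sigma_{0}=I$, and $\eta=\mathrm{diag}(1,-1,-1,-1)$. Hence \textit{every
full-rank separable two-qubit state has a neighborhood of sequentially local
states}. In particular, as white noise is added to any entangled two-qubit
state, it becomes sequentially local strictly before it becomes separable.

The criterion (\ref{crit}) also reaches beyond the quantum locality inequality.
Take
\begin{equation}
\rho_{\ast}=\tfrac{6}{11}|\psi^{-}\rangle\langle\psi^{-}|
+\tfrac{5}{22}\big(|{\uparrow\uparrow}\rangle\langle{\uparrow\uparrow}|
+|{\downarrow\downarrow}\rangle\langle{\downarrow\downarrow}|\big),
\end{equation}
for which $T=-(6,6,1)/11$. The left side of (\ref{crit}) is
$(5\sqrt{3}+\sqrt{27/5})/11<10.99/11$. On the other hand, the settings
$\mathbf{a}=-\mathbf{b}=(1,0,0)$ and
$\mathbf{a}_{\perp}=\mathbf{b}_{\perp}=(0,1,0)$ give
\begin{equation}
X^{2}+Y^{2}=144/121>1.
\end{equation}
Thus $\rho_{\ast}$ violates (\ref{qli}), yet it satisfies every inequality that
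follows from (\ref{loc}) and (\ref{causal}). Let each theory now stand for the
set of states that it describes under all measurement sequences. We obtain
\begin{equation}
\text{QM}\supsetneq\text{LT/LRT}\supseteq\text{LHS}\supsetneq\text{LQT},
\label{hie}
\end{equation}
where the first strict inclusion is Bell's theorem.

How wide can the last gap be? With $D$ anticommuting settings per site, put
$S_{i}=\gamma_{i}\otimes\gamma_{i}$. In a product state the local vectors
$\langle\bg\rangle$ have length at most $1$. Every LQT therefore obeys the
familiar analogue of (\ref{qli}) \cite{Clifford},
\begin{equation}
\sum_{i=1}^{D}\langle S_{i}\rangle\leq1. \label{qliD}
\end{equation}
\textit{For every $D$ divisible by $4$ there is a state of local dimension
$d=2^{D/2}$ that has a sequential LHS model and gives}
\begin{equation}
\sum_{i=1}^{D}\langle S_{i}\rangle=\sqrt{(D+2)/12}. \label{large}
\end{equation}
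This growth is optimal for LHS models up to a constant factor, since each hidden
state obeys $\sum_{i}|\Tr\rho_{\mu}\gamma_{i}|\leq\sqrt{D}$.

To construct the state, we make $R_{D}$ (with $\gamma_{i}^{\prime}=\gamma_{i}$)
positive by adding a separable state. Write $D=2m$. The $S_{i}$ commute, and
every nonempty product of distinct $S_{i}$ is traceless. Let $\rho_{s}$ be the
average of
\[
\frac{1}{d^{2}}\prod_{i=1}^{m-1}(I+S_{2i-1}S_{2i})
\]
over all permutations of the $D$ indices. This operator is positive and has unit
trace. It is diagonal in a product basis, because the local operators
$\gamma_{2i-1}\gamma_{2i}$ are normal and commute with each other. So $\rho_{s}$
is separable, and $\Tr[\rho_{s}S_{i}]=0$. Hence $\rho=(R_{D}+\rho_{s})/2$ has a
sequential LHS model and gives the value $Dx_{D}/2$ stated in (\ref{large}).

It remains to check that $\rho\geq0$. Let $z_{j}/d^{2}$ be the eigenvalue of
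$\rho_{s}$ when exactly $j$ of the $S_{i}$ equal $-1$. Counting the sign
patterns that agree within each of the first $m-1$ pairs gives
\[
z_{2i}=2^{m-1}\frac{\binom{m}{i}}{\binom{2m}{2i}},\qquad
z_{2i+1}=2^{m}\frac{\binom{m-1}{i}}{\binom{2m}{2i+1}}.
\]
Since $m$ is even, the standard bounds
$4^{n}/\sqrt{4n}\leq\binom{2n}{n}\leq4^{n}/\sqrt{2n}$ give $z_{m}\geq1/2$. The
ratio $z_{j+1}/z_{j}$ is $(j+1)/m$ for even $j$ and $m/(2m-j)$ for odd $j$, and
both are at least $j/m$. Therefore $z_{m+l}\geq\frac{1}{2}[1+l(l-1)/(2m)]$ for
$1\leq l\leq m$. The eigenvalue of $2d^{2}\rho$ at $j=m+l$ is
$1-2x_{D}l+z_{m+l}$, which is positive for $l\leq0$. For $1\leq l\leq m$ we use
$2x_{D}\leq1/\sqrt{m}$, valid for $m\geq2$, to bound it from below by
\[
\Big(1-\frac{l}{2\sqrt{m}}\Big)^{2}+\frac{1}{2}-\frac{l}{4m}>0 .
\]
This proves (\ref{large}).

One might now expect the range (\ref{werner}) to extend to $x=1/2$, as it does
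for single measurements and for fixed filters \cite{half,filters}. For LHS
models this is false. \textit{There is an $\epsilon>0$ such that $\rho_{W}(x)$
has no sequential LHS model for $x>1/2-\epsilon$, even if Alice measures at most
three times.} The threshold $1/2$ of (\ref{qli}) is thus beaten although QM is
assumed on one side only.

For the proof write Bob's hidden states as $(I-\bl\cdot\bs)/2$, now with
$|\bl|\leq1$ and an arbitrary distribution. Let $\nu_{h}$ be the distribution of
$\bl$ conditioned on $h$. Any sequential LHS model gives
\begin{equation}
\nu_{h}=\sum_{a}q_{a}\nu_{ha},\qquad\int\bl\,d\nu_{h}=x\,\br_{h}. \label{nu}
\end{equation}
We keep only histories of length at most three. Probability measures on the ball
form a weakly compact set, and the conditions (\ref{nu}) are closed. By
Tychonoff's theorem, the values $x\in[0,1]$ for which they can be solved form a
closed set. Rescaling $\bl$ shows that this set is an interval containing $0$.
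It is therefore enough to exclude $x=1/2$.

Let Alice use the Kraus operators $A_{ha}^{1/2}A_{h}^{-1/2}$. While
$|\br_{h}|<1$, she can in this way realize any decomposition
$\br_{h}=\sum_{a}q_{a}\br_{a}$ within the ball. In particular, for a unit vector
$\bw$ she can split $\br_{h}$ into the two ends $\br_{\pm}$ of the chord through
$\br_{h}$ parallel to $\bw$. These satisfy
$|\bw\cdot\br_{\pm}|\geq\sqrt{1-|\br_{h}|^{2}}\geq1-|\br_{h}|^{2}$. As in the
usual steering bound \cite{WJD}, (\ref{nu}) at $x=1/2$ then gives
\begin{equation}
\int|\bw\cdot\bl|\,d\nu_{h}\geq\tfrac{1}{2}\big(1-|\br_{h}|^{2}\big).
\label{chord}
\end{equation}

We use two classical facts about a measure $\nu$ on the sphere \cite{Groemer}.
The integrals $\int|\bw\cdot\bl|\,d\nu$ determine its even part, and the masses
of the hemispheres determine its odd part. Now suppose that a probability measure
$\nu$ on the ball obeys
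\begin{equation}
\int|\bw\cdot\bl|\,d\nu\geq\tfrac{1}{2}\quad\text{for all unit }\bw.
\label{tight}
\end{equation}
The average of the left side over $\bw$ is $\frac{1}{2}\int|\bl|\,d\nu$. So
$\nu$ lives on the sphere and, by continuity, equality holds for every $\bw$.
The even part of $\nu$ is then the uniform measure $u$. In particular, great
circles have zero mass.

If $\br_{h}=0$ and Alice has a measurement left, then $\nu_{h}$ obeys
(\ref{tight}). Splitting $0$ into $\pm\bw$ gives
$\nu_{h}=\frac{1}{2}(\nu_{+}+\nu_{-})$ with
$\int\bw\cdot\bl\,d\nu_{\pm}=\pm\frac{1}{2}$. Equality in (\ref{tight}) forces
$\nu_{\pm}$ to live on the hemispheres $\pm\bw\cdot\bl>0$. Every hemisphere thus
has mass $1/2$, and $\nu_{h}=u$.

Let $\bn_{1},\bn_{2},\bn_{3}$ be coplanar unit vectors at $120^{\circ}$ to each
other, and let $0<\delta<1$. Alice first splits $0$ into the three points
$\delta\bn_{i}$ with equal weights, with conditional distributions $\nu_{i}$.
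She may then try to undo this weak measurement \cite{Koashi}, splitting
$\delta\bn_{i}$ into $0$ and $\bn_{i}$ with weights $1-\delta$ and $\delta$. The
distribution is $u$ both at the start and after a return to $0$. So (\ref{nu})
gives probability measures $\xi_{i}$ with
\begin{gather}
\nu_{i}=(1-\delta)u+\delta\,\xi_{i},\nonumber\\
\tfrac{1}{3}(\xi_{1}+\xi_{2}+\xi_{3})=u,\qquad
\int\bl\,d\xi_{i}=\tfrac{1}{2}\bn_{i}. \label{xi}
\end{gather}
She may instead measure along a chord, so the same $\nu_{i}$ also obeys
(\ref{chord}). This gives $\int|\bw\cdot\bl|\,d\xi_{i}\geq(1-\delta)/2$.

Let $\delta\rightarrow0$ along a sequence on which the $\xi_{i}$ converge
weakly. The limits satisfy (\ref{tight}) and the last line of (\ref{xi}). Each
has even part $u$. Each lives on the hemisphere $\bn_{i}\cdot\bl>0$, because
$\int\bn_{i}\cdot\bl\,d\xi_{i}=\frac{1}{2}=\int|\bn_{i}\cdot\bl|\,d\xi_{i}$. Its
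density relative to $u$ is therefore $2$ on that hemisphere and $0$ elsewhere.
The average of three such densities is an integer multiple of $2/3$ and cannot
equal $1$. This contradicts (\ref{xi}) and completes the proof.

In summary, the distinction drawn in Ref.~\cite{CYZ} between locality and
quantum locality persists under all sequences of local measurements on a pair
[Eq.~(\ref{hie})]. It appears along the whole full-rank boundary of the
separable two-qubit states, and it grows without bound with the dimension. The
largest visibility at which the Werner state has a sequential LHS model
satisfies
\begin{equation}
\sqrt{5/27}\leq x_{\mathrm{LHS}}<1/2 .
\end{equation}
We have not determined its exact value, and our proof of the upper bound gives
no numerical gap. For general local theories the sequential threshold lies
between $\sqrt{5/27}$ and $1/K_{G}(3)$, and whether it is strictly below
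$1/K_{G}(3)$ remains open. To reveal nonlocality in the states found here, one
must leave the setting of one pair and two observers, for instance by measuring
several copies jointly \cite{copies} or by distributing a particle among further
separated parties \cite{broadcast}.

\end{document}
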